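\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\sG{{\mathcal G}}
\newcommand\sB{{\mathcal B}}
\newcommand\sS{{\mathcal S}}
\newcommand\sT{{\mathcal T}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\eps{\epsilon}
\newcommand\g{\gamma}
\newcommand\om{\omega}
\newcommand\s{\sigma}
\newcommand\De{\Delta}
\newcommand\oo{\infty}
\newcommand\sm{\setminus}
\newcommand\Aut{\mathrm{Aut}}

\begin{document}
\title[Self-avoiding walks on one-ended graphs]{Patterns, ratio limits, and polygons\\ for self-avoiding walks on one-ended graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-avoiding walk, connective constant, pattern theorem, ratio limit theorem, polygon, vertex-transitive graph, amenability}
\subjclass[2020]{05C30, 82B41}

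\begin{abstract}
Let $\s_n$ be the number of $n$-step self-avoiding walks from a given vertex of an infinite vertex-transitive graph $G$, and let $\mu$ be the \emph{connective constant}. The main result is that Kesten's pattern theorem and ratio limit theorem hold whenever $G$ has one end. In particular, $\s_{n+2}/\s_n\to\mu^2$, and $\s_{n+1}/\s_n\to\mu$ if $G$ is not bipartite. If $G$ is also amenable, then $\mu$ is the growth rate of the number of polygons. Versions of these results are proved for quasi-transitive graphs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A walk on a graph is \emph{self-avoiding} (a SAW) if its vertices are distinct. On a vertex-transitive graph, the number $\s_n$ of $n$-step SAWs from a given vertex satisfies $\s_n^{1/n}\to\mu$, where $\mu$ is the \emph{connective constant}. Much of the finer theory of SAWs on $\ZZ^d$ rests on three theorems of the early 1960s (see \cite[Chaps 3, 7]{ms}). Kesten \cite{K63} proved that every admissible pattern occurs with positive density on almost every long SAW, and he deduced that $\s_{n+2}/\s_n\to\mu^2$. Hammersley \cite{H61} proved that the number $p_n$ of $n$-step polygons also has growth rate $\mu$. The proofs use the cubes, reflections, and translations of $\ZZ^d$. Our purpose is to prove these theorems for graphs with no such structure.

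Here is the principal result.

\begin{theorem}\label{thm:main}
Let $G$ be an infinite, connected, locally finite, vertex-transitive, simple graph with one end.
\begin{enumerate}
\item[(a)] We have $\s_{n+2}/\s_n\to\mu^2$. If $G$ is not bipartite, then $\s_{n+1}/\s_n\to\mu$.
\item[(b)] If a pattern occurs on some doubly infinite SAW, there exists $\eta>0$ such that it occurs more than $\eta n$ times on all but an exponentially small proportion of the $n$-step SAWs.
\item[(c)] If $G$ is amenable, then $\limsup_{n\to\oo}p_n^{1/n}=\mu$.
\end{enumerate}
\end{theorem}

Kesten's method has been adapted to other Euclidean lattices and to lattice clusters (see \cite{M99,ms}), and a part of it was used in \cite{GL-strict} to prove strict inequalities for transitive graphs. See \cite{G-kites} for recent work on patterns. Graphs with more than one end may be studied by transfer matrices, as in \cite{AJ,LLP}. To our knowledge, parts (a) and (b) have not been proved before for general one-ended graphs. The closest predecessor of part (c) is the theorem of Grimmett \cite{G-poly} for quasi-transitive graphs of sub-exponential growth that possess a so-called square graph height function.

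The idea behind parts (a) and (b) comes from the lower bound $\mu\ge\sqrt{\De-1}$ of Grimmett and Li \cite{GL} for $\De$-regular transitive graphs. They use connectivity and Menger's theorem to find alternative routes for a long SAW. Side-edges are coloured blue if they are available and red if they are obstructed, and every red edge is shown to supply a blue one. Thus the walk has linearly many branchings, and these multiply. We follow the same plan, with side-edges replaced by detours through a prescribed pattern. A site is red if a distant part of the walk obstructs the detour, and in this case the obstruction itself supplies a branching. Part (c) uses the same connectivity lemma, but is otherwise proved by a different, spectral, argument.

Notation is collected in Section \ref{sec:notation}, and the detours are constructed in Section \ref{sec:basic}. Theorem \ref{thm:main} is restated for quasi-transitive graphs in Section \ref{sec:results}, with a discussion of its hypotheses. The proofs are in Section \ref{sec:proofs}.

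\section{Notation}\label{sec:notation}

Graphs $G=(V,E)$ are infinite, connected, locally finite, and simple. We write $d$ for graph-distance, $B(x,r)=\{y:d(x,y)\le r\}$, and $b(r)=\sup_x|B(x,r)|$. The graph is \emph{quasi-transitive} if its automorphism group $\Aut(G)$ has finitely many orbits on $V$. It has \emph{one end} if $G\sm X$ has exactly one infinite component for every finite $X\subset V$. Let $\sG$ be the class of quasi-transitive graphs with one end. The maximum degree $\De$ of such a graph satisfies $3\le\De<\oo$. The graph is \emph{amenable} if $\inf_F|\partial F|/|F|=0$, where $F$ ranges over non-empty finite sets of vertices and $\partial F$ is the edge-boundary.

For a walk $\g=(\g_0,\dots,\g_n)$, we write $|\g|=n$ and $\g[s,t]=(\g_s,\dots,\g_t)$. When no confusion can arise, a walk is identified with its set of vertices. A \emph{ray} is a SAW that is infinite in one direction. Let $\Sigma_n(v)$ be the set of $n$-step SAWs from $v$, let $\s_n(v)=|\Sigma_n(v)|$, and let $\s_n=\max_v\s_n(v)$. By sub-multiplicativity and a theorem of Hammersley \cite{H57}, for quasi-transitive $G$ there exists $\mu\ge1$ such that
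\begin{equation}\label{eq:mu}
\s_n\ge\mu^n,\qquad \lim_{n\to\oo}\s_n(v)^{1/n}=\mu\quad\text{for all } v\in V.
\end{equation}
A \emph{polygon} from $v$ is a walk of length $n\ge3$ that starts and ends at $v$ and has no other repetition. Let $p_n$ be the maximum over $v$ of the number of these, and let $\pi=\limsup_n p_n^{1/n}$. Since $p_n\le\s_{n-1}$, we have $\pi\le\mu$.

A \emph{pattern} is a pair $P=(\alpha,W)$, where $\alpha$ is a finite SAW with at least one edge, and $W\supseteq\alpha$ is a finite set of vertices. A walk \emph{contains} $P$ if it has $\alpha$ or its reversal as a sub-walk, and it visits no vertex of $W\sm\alpha$. Thus a pattern may prescribe vacant vertices as well as occupied edges. The \emph{copies} of $P$ are the patterns $(g\alpha,gW)$ with $g\in\Aut(G)$, and $\nu_P(\g)$ denotes the number of copies contained in $\g$.

The pattern $P$ is \emph{proper} if some doubly infinite SAW contains it. If $P$ is not proper then, by local finiteness, there exists $k$ such that no SAW contains $P$ with $k$ further steps on each side. We regard an edge as a pattern, with $W$ its pair of endvertices. A quasi-transitive graph has finitely many orbits of edges, and so there exists $k_0$ such that
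\begin{equation}\label{eq:k0}
\text{an edge of a SAW with at least $k_0$ steps on each side is proper.}
\end{equation}

We use Menger's theorem in the following form, valid in infinite graphs for finite $k$ (see \cite[Sects 3.3, 8.4]{Die}). If no set of fewer than $k$ vertices meets every path between two given sets, then these sets are joined by $k$ vertex-disjoint paths.

\section{Basic facts for one-ended graphs}\label{sec:basic}

In \cite{GL}, Menger's theorem provides routes from a SAW to infinity. We need routes that return to the walk, and that pass through a given pattern on the way.

\begin{theorem}\label{thm:detour}
Let $G\in\sG$ and $a\ge1$. There exists $r>a$ such that the following holds. Let $x\in V$, and let $P=(\alpha,W)$ be a proper pattern with $W\subseteq B(x,a)$. Let $\om$ be a finite SAW through $x$ whose endvertices lie outside $B(x,r)$. Then there is a SAW with the same initial and final vertices as $\om$ that contains $P$ and lies within $\om\cup B(x,r)$.
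\end{theorem}

The proof follows that of the next lemma, which is the only place where one-endedness is used.

\begin{lemma}\label{lem:local}
Let $G\in\sG$.
\begin{enumerate}
\item[(a)] For $a,J\ge1$, there exists $r=r(a,J)\ge 1$ with the following property. Let $x\in V$, $|X|\le J$, and $u,v\in B(x,a)\sm X$. If each of $u$, $v$ lies in a component of $G\sm X$ having at least $r$ vertices, then $u$ and $v$ are joined by a path in $B(x,r)\sm X$.
\item[(b)] We have $b(\ell)/\ell\to\oo$ as $\ell\to\oo$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose there is a counterexample $(x_r,u_r,v_r,X_r)$ for every $r$. By applying automorphisms and passing to a subsequence, we may assume that $(x_r,u_r,v_r)=(x,u,v)$ is constant, and that the indicator function of $X_r$ converges pointwise to that of some set $X$. Then $|X|\le J$, and $X\subseteq X_r$ for large $r$. The components of $u$ and $v$ in $G\sm X$ are therefore infinite, and so they coincide. Fix a path from $u$ to $v$ in $G\sm X$. For large $r$, it lies in $B(x,r)\sm X_r$, a contradiction.

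(b) Let $k\ge r(1,J)$, and let $X$ be the set of vertices at distance exactly $k$ from $x$. Then $B(x,k-1)$ is a component of $G\sm X$ with at least $k$ vertices. Some $w\in X$ has a neighbour in the infinite component of $G\sm X$, and $w$ has also a neighbour in $B(x,k-1)$. By part (a) applied at $w$, we must have $|X|>J$. Hence $b(\ell)\ge J(\ell-r(1,J))$ for all $J$ and $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detour}]
Let $r_0=r(a+1,b(a)+1)$ and $r=a+r_0$. Let $u$, $v$ be the endvertices of $\om$, and $y$, $y'$ those of $\alpha$. Since $P$ is proper, there are disjoint rays $\rho$, $\rho'$ from $y$, $y'$ that meet $W$ only at their initial vertices. Let $H$ be the subgraph of $G$ induced by
\[
\bigl(\om\cup B(x,r)\bigr)\sm\bigl(W\sm\{y,y'\}\bigr).
\]
It suffices to find two disjoint paths of $H$ from $\{u,v\}$ to $\{y,y'\}$, since these may be joined by $\alpha$. By Menger's theorem, we need only show, for each $z\in V$, that some path of $H\sm\{z\}$ joins these two sets.

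Let $\om_u$ be the part of $\om$ from $u$ to its first vertex in $B(x,a+1)$, and define $\om_v$ similarly from the other end. These walks are disjoint, they avoid $W$, and each has more than $r_0$ vertices. One of them, say $\om_u$, avoids $z$; let $u'$ be its final vertex. One of the two rays, say $\rho$, avoids $z$; let $y_1$ be its second vertex.

Set $X=W\cup\{z\}$. The vertices $u'$ and $y_1$ lie in $B(x,a+1)\sm X$, and their components in $G\sm X$ have at least $r_0$ vertices. By Lemma \ref{lem:local}(a), they are joined in $B(x,r)\sm X$. On adding $\om_u$ and the edge $\langle y_1,y\rangle$, we obtain a connection from $u$ to $y$ in $H\sm\{z\}$.
\end{proof}

\section{Self-avoiding walks on one-ended graphs}\label{sec:results}

We begin with the ratio limit theorem. A one-ended vertex-transitive graph is $3$-connected (see \cite[Lemma 2.4]{Bab}), and so the following includes Theorem \ref{thm:main}(a).

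\begin{theorem}\label{thm:ratio}
Let $G\in\sG$ be $3$-connected, and let $v\in V$. Then
\[
\lim_{n\to\oo}\frac{\s_{n+2}(v)}{\s_n(v)}=\mu^2.
\]
If $G$ is not bipartite, then $\s_{n+1}(v)/\s_n(v)\to\mu$.
\end{theorem}

Some condition on connectivity is needed. If each edge of $\ZZ^2$ is subdivided into four, then $\s_{4k+3}(v)=\s_{4k+1}(v)$ for every original vertex $v$, whereas $\mu>1$. We do not prove the one-step limit for bipartite graphs. That problem remains open for $\ZZ^d$ with $d=2,3,4$.

The next theorem includes Theorem \ref{thm:main}(c).

\begin{theorem}\label{thm:poly}
If $G\in\sG$ is amenable, then $\pi=\mu$.
\end{theorem}

In contrast with \cite{G-poly}, no height function is required and the growth may be exponential. The theorem applies, for example, to all Cayley graphs of the lamplighter groups, and of the Grigorchuk group, which has no graph height function \cite{GL-amen}. Neither hypothesis can be removed. The ladder is amenable with two ends, and has $\pi=1<\mu$. The regular tessellations of the hyperbolic plane are non-amenable with one end, and have $\pi<\mu$ (see \cite{MW,Pan}). We identify only the upper limit of $p_n^{1/n}$, whereas Hammersley showed for $\ZZ^d$ that the limit exists along even $n$.

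Theorem \ref{thm:ratio} will be deduced from the following pattern theorem. By \eqref{eq:mu}, it includes Theorem \ref{thm:main}(b).

\begin{theorem}\label{thm:pattern}
Let $G\in\sG$, and let $P$ be a proper pattern. There exist $\eta,\delta>0$ such that, for $v\in V$ and all large $n$,
\[
\bigl|\{\g\in\Sigma_n(v):\nu_P(\g)\le\eta n\}\bigr|\le\mu^ne^{-\delta n}.
\]
\end{theorem}

The condition on $P$ is necessary, since copies of an improper pattern occur only within a bounded number of steps of the two ends of a SAW. The theorem is false for the ladder. A U-turn across a rung is a proper pattern of that graph, but it can occur only in the leftmost or rightmost column of a SAW.

\section{Proofs of Theorems \ref{thm:ratio}--\ref{thm:pattern}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:pattern}]
Write $P=(\alpha,W)$. By quasi-transitivity, there exists $a$ such that, for every $x\in V$, we may fix a copy $P_x=(\alpha_x,W_x)$ with $W_x\subseteq B(x,a-1)$. Let $r$ be given by Theorem \ref{thm:detour}. For $\g\in\Sigma_n(v)$, we call the time $t$ \emph{$(T,N)$-clear} if
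\[
\g_s\notin B(\g_t,r)\qquad\text{whenever } T\le|s-t|\le N.
\]

We claim that, for each $T\ge r$, there exist $N=N(T)>T$ and $\eta=\eta(T)>0$ such that
\begin{equation}\label{eq:claim}
|\sB|\le\mu^n2^{-\eta n}\qquad\text{for large } n,
\end{equation}
where $\sB$ is the set of $\g\in\Sigma_n(v)$ that satisfy $\nu_P(\g)\le\eta n$ and have at least $n/2$ times that are $(T,N)$-clear.

The theorem follows from this claim. Let $T_1=r$ and $T_{j+1}=N(T_j)+1$. The intervals $[T_j,N(T_j)]$, $1\le j\le 2b(r)$, are disjoint. Since a SAW visits $B(\g_t,r)$ at most $b(r)$ times, each $t$ fails to be $(T_j,N(T_j))$-clear for at most $b(r)$ values of $j$. Therefore, for every $\g$, there exists $j\le 2b(r)$ for which at least half of the times are clear. We now sum \eqref{eq:claim} over $j$, and take the $\eta$ of the theorem to be $\min_j\eta(T_j)$.

We turn to the proof of \eqref{eq:claim}. Fix $T\ge r$. The constants $\eta$ and $N\ge20T$ will be chosen later, in that order.

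\smallskip\noindent\emph{1. Sites.}
Let $\g\in\sB$, and cut it at the multiples of $N$ into $k=\lceil n/N\rceil$ \emph{blocks}. Discard those clear times $t$ for which $[t-T,t+T]$ does not lie within a single block; there are at most $2T(k+1)$ of these. Discard also the boundedly many $t$ for which $\g_t$ is within distance $k_0+a$ of $\g_0$ or $\g_n$. For large $n$, at least $n/4$ clear times remain. From these we choose greedily a set $\sS=\sS(\g)$ of \emph{sites} such that the balls $D_t=B(\g_t,T)$, $t\in\sS$, are disjoint, and
\[
|\sS|\ge cn,\qquad\text{where } c=\frac1{4b(2T)}.
\]
For $t\in\sS$, let $\om_t=\g[t-T,t+T]$. Since $t$ is clear, the endvertices of $\om_t$ lie outside $B(\g_t,r)$, and the rest of the block containing $\om_t$ does not enter this ball.

\smallskip\noindent\emph{2. Each site is a branching.}
Colour $t\in\sS$ \emph{blue} if every visit of $\g$ to $W_{\g_t}$ occurs during $[t-T,t+T]$, and \emph{red} otherwise.

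If $t$ is blue, we apply Theorem \ref{thm:detour} to $\om_t$ and the pattern $P_{\g_t}$. If $t$ is red, there exists $s$ with $|s-t|>T$ and $\g_s\in W_{\g_t}$. By the choice of sites, $k_0\le s<n-k_0$. By \eqref{eq:k0}, the edge $\langle\g_s,\g_{s+1}\rangle$ is a proper pattern lying in $B(\g_t,a)$, and we apply Theorem \ref{thm:detour} to $\om_t$ and this edge. In either case we obtain a SAW $\om_t'$, with the same ends as $\om_t$, such that
\[
\om_t'\subseteq\om_t\cup B(\g_t,r)\subseteq D_t.
\]

Let $m=\lceil\eta n\rceil$. For $I\subseteq\sS$ with $|I|=m$, let $\g^I$ be obtained from $\g$ by replacing $\om_t$ by $\om_t'$ for each $t\in I$. The walk $\g^I$ need not be self-avoiding. However, each of its $k$ modified blocks is self-avoiding, by Step 1 and the disjointness of the $D_t$. Its length is at most $n+b(T)m$.

\smallskip\noindent\emph{3. The branchings can be recognized.}
Call a vertex \emph{marked} by a walk $\xi$ if either $\xi$ visits it more than once, or it belongs to $W'$ for some copy $(\alpha',W')$ of $P$ contained in $\xi$.

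For $t\in I$, the ball $D_t$ includes a vertex marked by $\g^I$. Indeed, if $t$ is blue then $\g^I$ contains $P_{\g_t}$. If $t$ is red, the vertex $\g_s$ is visited by $\om_t'$. Its original visit has not been removed, since $\g_s$ lies neither in $\om_t$ nor in any $D_{t'}$ with $t'\ne t$. It is thus visited twice.

There are few marked vertices. Let $D=\bigcup_{t\in I}D_t$. Every repeated vertex of $\g^I$ lies in $D$. If $\g^I$ contains a copy $(\alpha',W')$ with $W'\cap D=\varnothing$, then so does $\g$. Since $\nu_P(\g)\le m$ and $W'$ has diameter at most $2a$, the number of marked vertices is at most $Cm$, where $C=|W|+b(T+2a)$.

It follows that any walk $\xi$ equals $\g^I$ for at most $\Lambda^m$ pairs $(\g,I)$, where
\[
\Lambda=2^{C}\,b(T)\,2^{\De b(T)}.
\]
To see this, first specify one marked vertex in each $D_t$, $t\in I$, which may be done in at most $2^{Cm}$ ways. Next specify the centres of the $D_t$, in at most $b(T)^m$ ways. Finally, specify which edges within these balls belong to $\g$. The other edges of $\g$ are those of $\xi$, and a SAW from $v$ is determined by its edges. Note that $\Lambda$ depends on neither $\eta$ nor $N$.

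\smallskip\noindent\emph{4. Counting.}
Choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
\eta\le\frac1{2b(T)},\qquad \frac c{2\eta}\ge2e\Lambda\mu^{b(T)}.
\end{equation}
By \eqref{eq:mu}, there exists $C'$ such that $\s_j\le C'(\mu e^{\eta/8})^j$ for all $j\ge0$. For large $n$, each $\g^I$ is a concatenation of $k$ SAWs with total length at most $n+b(T)m\le2n$. The number of such walks from $v$ is at most
\[
\binom{2n+k}{k}(C')^k\,\mu^{n+b(T)m}\,e^{\eta n/4}.
\]
Choose $N$ so large that $\binom{2n+k}{k}(C')^k\le e^{\eta n/2}$ for large $n$. The last display is then at most $\mu^n(e\mu^{b(T)})^m$.

Each $\g\in\sB$ admits at least $(cn/m)^m\ge(c/2\eta)^m$ choices of $I$. By Step 3,
\[
|\sB|\Bigl(\frac c{2\eta}\Bigr)^m\le\mu^n\bigl(e\Lambda\mu^{b(T)}\bigr)^m,
\]
and \eqref{eq:claim} follows by \eqref{eq:eta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Write $\Sigma_n=\Sigma_n(v)$ and $s_n=\s_n(v)$. The set
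\[
\sQ=\{q\in\ZZ: s_{n+q}/s_n\to\mu^q\}
\]
is a subgroup of $\ZZ$. A \emph{switch} is a pair $(\alpha,\beta)$ of SAWs with the same initial vertex and the same final vertex, such that $(\alpha,W)$ is a proper pattern, where $W=\alpha\cup\beta$. In this case $(\beta,W)$ is proper also. We show first that
\begin{equation}\label{eq:gain}
|\beta|-|\alpha|\in\sQ\qquad\text{for every switch } (\alpha,\beta).
\end{equation}
Given Theorem \ref{thm:pattern}, this is Kesten's argument (see \cite{K63} and \cite[Sect.\ 7.3]{ms}), and we include it for completeness.

We may assume that $q=|\beta|-|\alpha|\ge1$. A \emph{slot} is an image $(g\alpha,g\beta)$ with $g\in\Aut(G)$. Let $A(\g)$ be the number of slots for which $\g$ contains $(g\alpha,gW)$, and $A'(\g)$ the number for which it contains $(g\beta,gW)$. Replacing $g\alpha$ by $g\beta$ is a bijection from pairs $(\g,\text{slot})$ counted by $A$ on $\Sigma_n$ to those counted by $A'$ on $\Sigma_{n+q}$. We write $\g\to\g'$ for such a replacement. Each vertex lies in boundedly many slots. Hence $A$ and $A'$ are $O(n)$ on $\Sigma_n$, and a replacement changes each of them by $O(1)$.

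By Theorem \ref{thm:pattern}, there exists $\eta>0$ such that the set
\[
\sT_n=\{\g\in\Sigma_n: A(\g)\ge\eta n,\ A'(\g)\ge\eta n\}
\]
omits at most $2\mu^ne^{-\delta n}$ walks, for some $\delta>0$ and large $n$. On $\sT_n$, the ratio $R=A/A'$ is bounded away from $0$ and $\oo$. By the bijection,
\[
s_{n+q}=\bigl|\{\g'\in\Sigma_{n+q}:A'(\g')=0\}\bigr|+\sum_{\g\in\Sigma_n}\ \sum_{\g\to\g'}\frac1{A'(\g')}.
\]
Since $s_n=\mu^ne^{o(n)}$, the first term and the contribution from $\g\notin\sT_n$ are negligible, and so
\[
s_{n+q}=\bigl(1+O(1/n)\bigr)\sum_{\g\in\sT_n}R(\g).
\]
On applying the bijection twice,
\[
s_{n+2q}\ge\sum_{\g\in\sT_n}\ \sum_{\g\to\g'\to\g''}\frac1{A'(\g')A'(\g'')}=\bigl(1+O(1/n)\bigr)\sum_{\g\in\sT_n}R(\g)^2.
\]
By the Cauchy--Schwarz inequality, $s_ns_{n+2q}\ge(1-O(1/n))s_{n+q}^2$. That is, the quantity $\phi_n=\log(s_{n+q}/s_n)-q\log\mu$ satisfies
\begin{equation}\label{eq:convex}
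\phi_{n+q}\ge\phi_n-\frac Cn
\end{equation}
for some $C$ and all large $n$.

Suppose $\phi_n\ge\eps>0$ for infinitely many $n$. By \eqref{eq:convex}, there exists $\theta>0$ such that, for such $n$, we have $\phi_{n+iq}\ge\eps/2$ for $0\le i<h=\lfloor\theta n\rfloor$. On summing over $i$, we obtain $\log(s_{n+hq}/s_n)\ge hq\log\mu+h\eps/2$, in contradiction of \eqref{eq:mu}. The possibility that $\phi_n\le-\eps$ infinitely often is excluded in the same way, using $\phi_{n-iq}$ for $1\le i\le h$. Thus $\phi_n\to0$, and \eqref{eq:gain} is proved.

It remains to find switches. Let $\Gamma$ be a cycle of $G$. Since $G$ is $3$-connected, Menger's theorem provides, for each $j$, three disjoint paths from $\Gamma$ to the set of vertices at distance at least $j$ from $\Gamma$. We may take each to meet $\Gamma$ only at its first vertex. As in the proof of \cite[Thm 4.1(a)]{GL}, local finiteness then yields three disjoint rays with the same property. Their initial vertices divide $\Gamma$ into arcs with lengths $l_1$, $l_2$, $l_3$. For any two of the rays, the two routes around $\Gamma$ between their initial vertices form a switch. By \eqref{eq:gain}, $\sQ$ contains
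\[
l_2+l_3-l_1,\qquad l_3+l_1-l_2,\qquad l_1+l_2-l_3,
\]
and hence also their sum, which is the length of $\Gamma$.

By $3$-connectedness again, the endvertices of any given edge are joined by two further internally disjoint paths, with lengths $l$ and $l'$ say. There are therefore cycles with lengths $1+l$, $1+l'$, and $l+l'$, so that
\[
2=(1+l)+(1+l')-(l+l')\in\sQ.
\]
If $G$ is not bipartite, it has an odd cycle, and then $1\in\sQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Suppose on the contrary that $\pi<\lambda<\mu$. We shall show that a certain random walk, whose steps are long SAWs, has exponentially small return probabilities. This is incompatible with amenability, as in Kesten's criterion \cite{K59}. The division of closed walks according to their self-intersections is in the spirit of Janzer's counts of cycles in finite graphs \cite{Jan}.

\smallskip\noindent\emph{1. Closed walks with few repetitions.}
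We claim that, if $\eps>0$ is small and $N$ is large, the following holds for all $x\in V$:
\begin{equation}\label{eq:closed}
\begin{gathered}
\text{at most $\lambda^N$ closed walks of length $N$ from $x$}\\
\text{visit $(1-\eps)N$ or more distinct vertices.}
\end{gathered}
\end{equation}
A \emph{loop} is either a polygon, or an edge traversed there and back. Fix $\lambda_0\in(\pi,\lambda)$ and $C_0\ge1$ such that there are at most $C_0\lambda_0^j$ loops of length $j$ from any vertex. Follow a closed walk as in \eqref{eq:closed}, erasing loops as they are formed. The entire walk is erased, as $k$ loops completed at times $t_1<\dots<t_k=N$, with lengths summing to $N$. Each $t_i$ is the time of a return to a vertex already visited, so that $k\le\eps N+1$. Given these times and lengths, the walk is rebuilt by inserting the loops in reverse order, each at a known position. The number of walks is therefore at most
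\[
\lambda_0^N\sum_{k\le\eps N+1}\binom{N-1}{k-1}^2C_0^k,
\]
and \eqref{eq:closed} follows. By decreasing $\eps$, we may assume also that
\begin{equation}\label{eq:eps}
\lambda^N\le(\mu e^{-\eps})^n\qquad\text{whenever } n\le N\le(1+\eps)n.
\end{equation}

\smallskip\noindent\emph{2. Mass transport.}
Let $o_1,o_2,\dots$ represent the finitely many orbits of $V$. Choose $d_0$ such that every vertex is within distance $d_0$ of every orbit, and let $w=1/b(d_0)$. By amenability, there are finite sets $F_j$ with $|\partial F_j|/|F_j|\to0$. For any fixed distance, the proportion of $F_j$ lying within that distance of its complement tends to $0$. By passing to a subsequence, we may assume that the proportion of $F_j$ in the orbit of $o_i$ converges to some $w_i$. Then $\sum_iw_i=1$ and $w_i\ge w$.

Let $f:V^2\to[0,\oo)$ be invariant under the diagonal action of $\Aut(G)$, and vanish when its arguments are sufficiently far apart. Then
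\begin{equation}\label{eq:mtp}
\sum_iw_i\sum_yf(o_i,y)=\sum_iw_i\sum_yf(y,o_i),
\end{equation}
since each side equals $\lim_j|F_j|^{-1}\sum_{x,y\in F_j}f(x,y)$. This is a case of the mass-transport principle of \cite{BLPS}. It implies, for $0\le s\le L$ and $z\in V$, that
\begin{equation}\label{eq:through}
\text{at most $\s_L/w$ SAWs $\om$ of length $L$ satisfy $\om(s)=z$,}
\end{equation}
where $\om(s)$ denotes the position of $\om$ after $s$ steps.

\smallskip\noindent\emph{3. The random walk.}
Let $L$ be large, and set
\[
\ell=\Bigl\lfloor\frac{\eps L}{4\log\De}\Bigr\rfloor\le\frac{\eps L}4,\qquad\kappa=\frac1{b(\ell)}.
\]
By Lemma \ref{lem:local}(b) and the bound $b(\ell)\le\De^{\ell+1}$,
\begin{equation}\label{eq:kappa}
L\kappa\to0\ \text{ as } L\to\oo,\qquad\text{and}\qquad\kappa\ge\De^{-1}e^{-\eps L/4}.
\end{equation}
Let $S(x,y)$ be the number of $L$-step SAWs from $x$ to $y$, divided by $\s_L$. Let $K(x,y)=\kappa$ if $d(x,y)\le\ell$, and $K(x,y)=0$ otherwise. The matrices $S$, $K$, and $Q=KSK$ are symmetric and invariant, with row-sums at most $1$. Define
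\[
v_0=\kappa,\qquad v_M=\sup_{x,y}Q^M(x,y)\quad(M\ge1),\qquad q_M=\sum_iw_iQ^M(o_i,o_i).
\]
The sequence $(v_M:M\ge0)$ is non-increasing. By the Cauchy--Schwarz inequality, $v_M\le q_M/w$ for even $M\ge2$.

Since $b(\ell)\le b(d_0)|B(x,\ell)|$ for all $x$, the row-sums of $K$ are at least $w$. Those of $S$ equal $1$ on some orbit. Hence, for $F=F_j$ with $j$ large, the unit vector $f=|F|^{-1/2}1_F$ satisfies $\langle f,Qf\rangle\ge c_0$, where $c_0=w^3/2$. By the spectral theorem and Jensen's inequality,
\begin{equation}\label{eq:lower}
|F|\,v_M\ge\langle f,Q^Mf\rangle\ge c_0^M\qquad\text{for even } M\ge2.
\end{equation}
The set $F$ depends on $L$ but not on $M$, and $c_0$ depends on neither.

\smallskip\noindent\emph{4. A quadratic inequality.}
Let $M\ge2$. A \emph{chain} from $x$ is a sequence $(x_0,\om_1,x_1,\dots,\om_M,x_M)$ with $x_0=x_M=x$, in which $\om_i$ is an $L$-step SAW that starts in $B(x_{i-1},\ell)$ and ends in $B(x_i,\ell)$. We give it weight $(\kappa^2/\s_L)^M$, so that the chains from $x$ have total weight $Q^M(x,x)$. Let $Y$ be the number of quadruples $(i,s,i',s')$ such that $i\ne i'$ and $\om_i(s)=\om_{i'}(s')$.

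Consider first the chains with $Y\le\eps LM/2$. Join the ends of each $\om_i$ to $x_{i-1}$ and $x_i$ by shortest paths. The result is a closed walk from $x$ with length $N$ satisfying $LM\le N\le(L+2\ell)M$. It visits at least
\[
LM-Y\ge N-2\ell M-\eps LM/2\ge(1-\eps)N
\]
distinct vertices. The chain is determined by this walk and the lengths of the $2M$ shortest paths, and there are at most $(\ell+1)^{2M}\le\kappa^{-2M}$ choices for these lengths. By \eqref{eq:closed}, \eqref{eq:eps}, and $\s_L\ge\mu^L$, such chains have total weight at most $e^{-\eps LM}$.

For the other chains we use Markov's inequality. Fix $(i,s,i',s')$, and let $j\in\{1,\dots,M-1\}$ be congruent to $i'-i$ modulo $M$. Let $f(x,z)$ be the weight of the chains from $x$ with $\om_i(s)=\om_{i'}(s')=z$. We calculate $\sum_xf(x,z)$ by fixing $\om_i$ and $\om_{i'}$, and summing over the two stretches of the chain between them. These contribute an entry of $KQ^{j-1}K$ and an entry of $KQ^{M-j-1}K$, which are at most $v_{j-1}$ and $v_{M-j-1}$, respectively. By \eqref{eq:through},
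\[
\sum_xf(x,z)\le w^{-2}v_{j-1}v_{M-j-1},\qquad z\in V.
\]
By \eqref{eq:mtp}, the same bound holds for $\sum_hw_h\sum_zf(o_h,z)$. Each $j$ arises from $M(L+1)^2$ quadruples. Therefore,
\[
q_M\le e^{-\eps LM}+\frac{2}{\eps LM}\cdot\frac{M(L+1)^2}{w^2}\sum_{j=1}^{M-1}v_{j-1}v_{M-j-1}.
\]
We deduce that there exists $C_1$, independent of $L$ and $M$, such that
\begin{equation}\label{eq:quad}
v_M\le C_1e^{-\eps LM}+C_1L\sum_{j=0}^{M-2}v_jv_{M-2-j}\qquad\text{for even } M\ge2.
\end{equation}

\smallskip\noindent\emph{5. The contradiction.}
Let $\zeta=2/c_0$ and $A=4\zeta$. We claim that, if $L$ is large,
\begin{equation}\label{eq:upper}
v_M\le u_M:=\frac{A\kappa\,\zeta^{-M}}{(M+1)^2},\qquad M\ge0.
\end{equation}
This holds for $M=0,1$, since $v_1\le v_0=\kappa$. Let $M\ge2$ be even, and assume \eqref{eq:upper} for all smaller indices. Since
\[
\sum_{j=0}^{M-2}\frac1{(j+1)^2(M-1-j)^2}\le\frac{16}{M^2}\le\frac{64}{(M+2)^2},
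\]
the second term of \eqref{eq:quad} is at most $64C_1A\zeta^3(L\kappa)\,u_{M+1}$. By \eqref{eq:kappa}, the first term is at most $C_1\De\kappa e^{-\eps LM/2}$. Since $L\kappa\to0$, we may fix $L$, independently of $M$, such that each term is at most $\frac12u_{M+1}$. Then $v_{M+1}\le v_M\le u_{M+1}\le u_M$, and \eqref{eq:upper} follows by induction.

By \eqref{eq:lower} and \eqref{eq:upper}, we have $c_0^M\le A|F|(c_0/2)^M$ for all even $M\ge2$. This is false for large $M$, and we conclude that $\pi=\mu$.
\end{proof}

\end{document}
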